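\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BE}{\mathbb E}
\newcommand{\CA}{\mathcal A}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Non-solvable representations of subgroups of $\Out(F_n)$]{Subgroups of $\Out(F_n)$ that are not essentially polynomial have non virtually solvable representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

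\begin{abstract}
We determine which subgroups of $\Aut(F_n)$ and $\Out(F_n)$ act on the homology of some finite cover by a non virtually solvable group. All of them do, except those that have a finite index subgroup with a term of its derived series consisting of polynomially growing automorphisms. The exceptions cannot be avoided: they are virtually solvable in every complex representation of $\Aut(F_{n+2})$. This answers the free group version of a question of Lubotzky, and contains Hadari's theorem for surfaces with boundary. We deduce that a subgroup of $\Out(F_n)$ is solvable, or nilpotent, whenever its images in the finite quotients of $\Out(F_n)$ are, and that Platonov's theorem on Frattini subgroups holds for every subgroup of $\Out(F_n)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F=F_n$ be a free group of rank $n\geq 2$. The groups $\Aut(F_n)$, $n\ge 3$, and $\Out(F_n)$, $n\geq 4$, are not linear. To apply the theory of linear groups to one of their subgroups, one needs a representation that retains enough of that subgroup.

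Lubotzky asked whether every non virtually solvable subgroup of a mapping class group remains non virtually solvable in some finite dimensional representation of the mapping class group. Hadari \cite{H1} answered this positively for surfaces with boundary. For free groups the same question has a negative answer. Formanek and Procesi \cite{FP} found a nonabelian free subgroup of $\Aut(F_3)$ whose image in every representation is virtually solvable (see also \cite{AG}). The problem is therefore one of classification.

\begin{question}\label{q}
Which subgroups of $\Aut(F_n)$ and $\Out(F_n)$ have non virtually solvable image in a representation of the ambient group?
\end{question}

A characteristic finite index subgroup $K<F$ gives a \emph{homological representation}
$$\rho_K:\Aut(F)\to \GL(H_1(K,\BZ)).$$
For a prime $p$, the \emph{mod $p$ tower} is defined by $K_0=F$ and $K_{r+1}=K_r^p[K_r,K_r]$.

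An automorphism, or its outer class, is \emph{polynomially growing} if the length of each conjugacy class grows at most polynomially under iteration. Call a subgroup of $\Aut(F)$ or $\Out(F)$ \emph{essentially polynomial} if it has a finite index subgroup $\Gamma_0$ such that some term $\Gamma_0^{(j)}$ of the derived series consists of polynomially growing elements. Examples are the virtually abelian groups, the group $\Inn(F)$, and the group of maps $x_n\mapsto ax_nb$, with $a,b\in F_{n-1}$, that fix $F_{n-1}$.

For $m>n$ we regard $\Aut(F_n)$ as the subgroup of $\Aut(F_m)$ that preserves $F_n$ and fixes the additional generators.

\begin{theorem}\label{main}
Let $\Gamma\le\Aut(F_n)$, let $p$ be a prime and let $m\geq n+2$. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ is not essentially polynomial.
\item In the mod $p$ tower, $\rho_{K_r}(\Gamma)$ is not virtually solvable for all large $r$.
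\item The image of $\Gamma$ in some homological representation is not virtually solvable.
\item The image of $\Gamma$ in some finite dimensional complex representation of $\Aut(F_m)$ is not virtually solvable.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{out}
If $\Gamma\leq\Out(F_n)$ is not essentially polynomial, then there is a representation $\Out(F_n)\to\GL_N(\BZ)$ in which the image of $\Gamma$ is not virtually solvable.
\end{corollary}

Thus the obstruction of Formanek and Procesi is the only one, and a single explicit sequence of representations detects every subgroup that escapes it. The additional generators in (4) are needed only for the implication (4)$\Rightarrow$(1). Some are necessary when $n=2$, since $\Aut(F_2)$ is linear. We do not address whether they can be omitted for larger $n$.

Earlier work treats the whole group, single elements, or mapping classes. Grunewald and Lubotzky \cite{GL} showed that many homological representations of $\Aut(F_n)$ have arithmetic image. Koberda \cite{Ko} showed that homological representations detect nontrivial elements. Eigenvalues off the unit circle were found by Hadari \cite{H2} for fully irreducible automorphisms and for surfaces with boundary, and by Liu \cite{Liu} for all compact orientable surfaces.

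A group of polynomially growing mapping classes is virtually abelian. So Theorem \ref{main} also recovers the existence of the covers in \cite{H1}, now with a $p$-group of deck transformations. Our proof does not use the results of \cite{H1,H2,Liu}.

\subsection{Theorem \ref{main}, finite quotients and random walks}
When representations are replaced by finite quotients, the exceptional subgroups disappear.

\begin{theorem}\label{finite}
A subgroup of $\Out(F_n)$ is solvable if and only if its image in every finite quotient of $\Out(F_n)$ is solvable. The same holds with ``nilpotent'' in place of ``solvable''.
\end{theorem}

The \emph{finite index Frattini subgroup} of a group is the intersection of its maximal subgroups of finite index. By a theorem of Platonov it is nilpotent for finitely generated linear groups (see \cite[Chapter 4]{We}). Ivanov conjectured the analogue for subgroups of mapping class groups. Masbaum and Reid \cite{MR} proved this for normal subgroups, and Detcherry and Kalfagianni \cite{DK} recently proved the conjecture using quantum representations. We obtain the statement for automorphisms of free groups.

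\begin{corollary}\label{frattini}
The finite index Frattini subgroup of any subgroup of $\Out(F_n)$ or $\Aut(F_n)$ is nilpotent.
\end{corollary}

Lubotzky's question was motivated by the group sieve. Lubotzky and Meiri \cite{LM} proved that in a finitely generated, non virtually solvable subgroup of $\GL_N(\BC)$, a random walk is exponentially unlikely to be at a proper power. Corollary \ref{out} transfers this at once.

\begin{corollary}
Let $\Gamma\le\Out(F_n)$ be generated by a finite symmetric set containing $1$, and suppose $\Gamma$ is not essentially polynomial. The probability that the associated random walk is at a proper power decays exponentially with the number of steps.
\end{corollary}

\subsection{Sketch of the proof of Theorem \ref{main}}
The main implication is (1)$\Rightarrow$(2). Suppose that every $\rho_{K_r}(\Gamma)$ is virtually solvable. Each of these groups has a triangularizable subgroup of finite index, but the index depends on $r$. Controlling it is the central difficulty in \cite{H1}. We avoid the difficulty by using an inequality in which the index does not appear. There are three steps.
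\begin{enumerate}
\item In Section \ref{pp} we use attracting laminations to find a ping-pong pair in $\Gamma$. After passing to a subgroup, it preserves a homomorphism $\xi:K\to\BZ$ on some term $K$ of the tower. The Magnus matrix of a random word of length $m$ then has $\xi$-degrees growing at a rate proportional to $m$.
\item In Section \ref{spec} we specialize these matrices along finite $p$-group quotients, keeping one variable $z$ to record $\xi$. A fixed proportion of the resulting eigenvalues have $z$-degree at least proportional to $m$.
\item In Section \ref{diff} we show that in a virtually solvable group, the root mean square of these degrees is $O(\sqrt m)$. The constant does not depend on the specialization, so the two estimates conflict.
\end{enumerate}
The use of specialized Magnus matrices and of residual torsion free nilpotence comes from \cite{H1,H2}. The ping-pong is that of Bestvina, Feighn and Handel \cite{BFH1}, with the positions of segments recorded. The third step adapts the standard martingale estimate for harmonic cocycles (compare \cite{NP}).

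\section{Ping-pong systems}\label{pp}

Let $T$ be the Cayley tree of $F$ for a fixed basis. A \emph{line} is a bi-infinite geodesic in $T$, and a \emph{segment} is a finite geodesic of positive length. An automorphism $W$ acts on $\partial F$, hence on lines, and $W(g\ell)=W(g)W(\ell)$. Inner automorphisms act by translations.

For segments $\sigma,\sigma'$, write $\sigma\xrightarrow{W}\sigma'$ if $W(\ell)\supset\sigma'$ for every line $\ell\supset\sigma$. These relations compose, and $\sigma\xrightarrow{W}\sigma'$ implies $g\sigma\xrightarrow{W}W(g)\sigma'$. By continuity, if $W(\ell)\supset\sigma'$ then $\sigma\xrightarrow{W}\sigma'$ for some $\sigma\subset\ell$.

Let $\Phi$ be the free group on $a,b$. We call $a^{\pm1},b^{\pm1}$ its \emph{letters}.

\begin{definition}
A \emph{ping-pong system} in $\Gamma\le\Aut(F)$ consists of a homomorphism $\Phi\to\Gamma$, a segment $\tau_s$ for each letter $s$, and an element $1\neq u\in F$, subject to the following condition. For all letters $s,t$ with $t\neq s^{-1}$ there is $g\in F$ such that
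$$\tau_s\xrightarrow{t}g\tau_t,\qquad\text{and also}\quad \tau_s\xrightarrow{a}gu\tau_a\quad\text{if }t=a.$$
\end{definition}

Changing the images of $a$ and $b$ by inner automorphisms only changes the elements $g$. So the existence of a ping-pong system depends only on the image of $\Gamma$ in $\Out(F)$. This section establishes the following.

\begin{prop}\label{exists}
A subgroup that is not essentially polynomial contains a ping-pong system.
\end{prop}

\subsection{Filtrations and laminations}\label{facts}
Let $\IA_n(3)$ be the kernel of the action of $\Out(F)$ on $H_1(F,\BZ/3)$. An element of $\IA_n(3)$ fixes each of its periodic free factor systems, and each component of such a system \cite[Theorem B]{HM}.

A \emph{filtration} is a strictly increasing chain of free factor systems from $\emptyset$ to $\{[F]\}$. It has at most $2n-1$ steps. In a maximal filtration invariant under a subgroup of $\IA_n(3)$, each step creates one new component $[B]$. Let $\CA$ be the free factor system of $B$ given by the previous term. The step $(B,\CA)$ is a \emph{one-edge} step if
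\begin{itemize}
\item $B\cong\BZ$ and $\CA=\emptyset$, or
\item $B=A*A'$ and $\CA=\{[A],[A']\}$, or
\item $B=A*\langle t\rangle$ and $\CA=\{[A]\}$.
\end{itemize}
Otherwise it is a \emph{multi-edge} step. An element is \emph{irreducible} for a step if it preserves no free factor system strictly between its two terms. We use the following known results.

\smallskip
\noindent\textbf{(A)} An element that preserves a filtration with only one-edge steps is polynomially growing. Conversely, a finitely generated subgroup of $\IA_n(3)$ with polynomially growing elements preserves such a filtration \cite{BFH2}.

\smallskip
\noindent\textbf{(B)} If a subgroup of $\IA_n(3)$ preserves a multi-edge step, then it either contains an element irreducible for that step or preserves an intermediate free factor system. This is \cite[Theorem C]{HM} for finitely generated subgroups, and follows from \cite[Theorem 1]{GH} in general.

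\smallskip
\noindent\textbf{(C)} An attracting lamination $\Lambda$ is the weak closure of a birecurrent, nonperiodic line, called a generic leaf. There is a homomorphism $\mathrm{PF}_\Lambda:\mathrm{Stab}(\Lambda)\to\mathbb R$ that is positive exactly on the elements for which $\Lambda$ is attracting \cite[\S\S3.1, 3.3]{BFH1}.

\smallskip
\noindent\textbf{(D)} Let $\ell$ be a generic leaf of an attracting lamination of $\phi$. Replace $\phi$ by a suitable power, and let $W$ represent it. There is a segment $\sigma\subset\ell$ with the following property: for each segment $\sigma'\subset\ell$ and all large $j$, we have $\sigma\xrightarrow{W^j}g\sigma'$ for some $g\in F$.

To see this, take a relative train track map in which the lamination corresponds to an aperiodic stratum $H_r$. Suppose a line contains a long enough $r$-legal piece of $\ell$. By bounded cancellation, its $j$-th tightened image contains the $j$-th tightened image of an $H_r$-edge in the middle of that piece. Every segment of $\ell$ occurs in all high images of that edge \cite[\S\S3.1, 4.2]{BFH1}. Bounded cancellation carries the statement over to $T$.

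\smallskip
\noindent\textbf{(E)} Let $\phi\in\IA_n(3)$ be irreducible for a multi-edge step $(B,\CA)$. It has a unique attracting lamination $\Lambda^+(\phi)$ carried by $B$ and not by $\CA$. Each leaf of $\Lambda^+(\phi)$ not carried by $\CA$ is dense in it \cite[Lemma 3.1.15]{BFH1}. Put $\Lambda^-(\phi)=\Lambda^+(\phi^{-1})$. By (C), $\Lambda^+(\phi)\ne\Lambda^-(\phi)$.

After passing to a power of $\phi$, every line carried by $B$ is weakly attracted to $\Lambda^+(\phi)$, or has $\Lambda^-(\phi)$ in its closure, or is carried by the nonattracting subgroup system of $\phi|_B$ \cite[Theorem H]{HM}. That system is $\CA$, possibly together with one cyclic subgroup \cite[Theorem F and Part III, \S1]{HM}. Here \emph{weakly attracted} means that each segment of a generic leaf has a translate in all high iterates of the line.

\subsection{Proof of Proposition \ref{exists}}

\begin{lemma}\label{four}
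Suppose $\phi,\psi\in\IA_n(3)$ are irreducible for the same multi-edge step, and that the four laminations $\Lambda^\pm(\phi)$, $\Lambda^\pm(\psi)$ are distinct. Then $\langle\phi,\psi\rangle$ contains a ping-pong system.
\end{lemma}

\begin{proof}
Pass to powers so that (D) and (E) apply to $\phi^{\pm1}$ and $\psi^{\pm1}$. Choose representatives $W_a,W_b$ of $\phi,\psi$, and put $W_{s^{-1}}=W_s^{-1}$. Let $\Lambda_s$ be the lamination $\Lambda^+$ of $W_s$. Let $\ell_s$ be a generic leaf of it, and let $\sigma_s\subset\ell_s$ be given by (D).

Fix $t\neq s^{-1}$. The line $\ell_s$ is not periodic and is not carried by $\CA$. If its closure $\Lambda_s$ contained $\Lambda_{t^{-1}}$, then $\ell_{t^{-1}}$ would be dense in $\Lambda_s$ by (E), and the two laminations would be equal. So $\ell_s$ is weakly attracted to $\Lambda_t$. Hence there is a segment of $\ell_s$ that is related, by some power of $W_t$, to a translate of $\sigma_t$. Let $\tau_s\subset\ell_s$ contain these segments for the three letters $t\ne s^{-1}$.

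By recurrence, $\ell_a$ contains $u\tau_a$ for some $u\neq1$. Apply (D) to $\sigma'=\tau_t$ when $t\ne a$, and to a segment of $\ell_a$ containing $\tau_a\cup u\tau_a$ when $t=a$. This shows that $s\mapsto W_s^j$ defines a ping-pong system for all large $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exists}]
Let $\Gamma\le\IA_n(3)$ contain no ping-pong system. We show that $\Gamma^{(6n)}$ consists of polynomially growing elements.

Take a maximal $\Gamma$-invariant filtration, and suppose it has a multi-edge step. Consider the pairs $\{\Lambda^+(\phi),\Lambda^-(\phi)\}$, for $\phi\in\Gamma$ irreducible for this step. By Lemma \ref{four}, any two of them intersect. A family of pairwise intersecting pairs either has a common element or consists of the three sides of a triangle. So there is a $\Gamma$-invariant set of at most three laminations that meets every pair.

The group $\Gamma^{(2)}$ fixes each lamination $\Lambda$ in this set, so $\Gamma^{(3)}$ lies in the kernel of each $\mathrm{PF}_\Lambda$. By (C), no element of $\Gamma^{(3)}$ is irreducible for the step. By (B), $\Gamma^{(3)}$ preserves a strictly longer filtration.

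Repeat the argument with $\Gamma^{(3)}$. Since filtrations have at most $2n-1$ steps, $\Gamma^{(6n)}$ preserves a filtration with only one-edge steps. Now apply (A).
\end{proof}

\subsection{Passing to normal subgroups}
It will be important that a ping-pong system can be moved into any nontrivial normal subgroup of $\Phi$ without changing $u$.

\begin{lemma}\label{normal}
Fix a ping-pong system and let $1\neq N\lhd\Phi$. There is a homomorphism $\Phi\to N$ whose composition with $\Phi\to\Gamma$ is a ping-pong system with the same $\tau_s$ and the same $u$.
\end{lemma}

\begin{proof}
Choose $w\in N$ that is not a power of a letter. For large $j$, the reduced form of
$$X=(a^jwa^{-j})(b^jwb^{-j})(a^{-j}wa^{j})$$
begins and ends with $a$. Exchanging $a$ and $b$ in this expression, with $w$ unchanged, gives $Y\in N$ that begins and ends with $b$. Send $a\mapsto X$ and $b\mapsto Y$. The image of each letter $t$ is a reduced word that begins and ends with $t$. Composing the given relations along this word gives the required ones.
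\end{proof}

\section{Finding large eigenvalues in finite specializations}\label{spec}

Fix a prime $p$, a finitely generated residually torsion free nilpotent group $G$, and a homomorphism $\xi:G\to\BZ$. The \emph{degree} of $f\in\BZ[G]$ is the maximum of $\xi$ on its support, with $\deg0=-\infty$. The degree of a vector or matrix is the largest degree of an entry. For $M\in\GL_d(\BZ[G])$, subadditivity lets us define
$$s(M)=\lim_{j\to\infty}\frac{\deg M^j}{j}=\inf_{j\geq1}\frac{\deg M^j}{j}.$$
This number is invariant under conjugation.

For a representation $\theta:G\to\GL_D(\BC)$, put $\theta_z(g)=z^{\xi(g)}\theta(g)$. Applying $\theta_z$ to each entry gives $\theta_z(M)\in\GL_{dD}(\BC[z^{\pm1}])$. Let $k$ be an algebraic closure of $\BC(z)$, with an absolute value extending $|f|=e^{\deg_zf}$. We show that $s(M)$ is nearly realized by a fixed proportion of the eigenvalues of a specialization.

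\begin{prop}\label{special}
Let $M_1,\dots,M_q\in\GL_d(\BZ[G])$ satisfy $s(M_i)>1$. There is a representation $\theta:G\to\GL_D(\BC)$, with image a finite $p$-group, such that each $\theta_z(M_i)$ has at least $D$ eigenvalues $\lambda\in k$, counted with multiplicity, with
$$\log|\lambda|\geq s(M_i)-1.$$
\end{prop}

\subsection{Making group ring elements invertible}
The next lemma plays the role that the stabilization of vertex subgraphs plays in \cite{H2}.

\begin{lemma}\label{invert}
Let $Q$ be a finitely generated torsion free nilpotent group and let $0\neq f\in\BZ[Q]$. There is a complex representation $\theta$ of $Q$, with image a finite $p$-group, such that $\theta(f)$ is invertible.
\end{lemma}

\begin{proof}
Choose a central series $Q=Q_0>\dots>Q_h=1$ with infinite cyclic quotients. We treat $f\in\BZ[Q_j]$ by downward induction on $j$. The case $j=h$ is clear.

Let $y$ generate $Q_j$ modulo $Q_{j+1}$, and write $f=\sum_lf_ly^l$ with $f_l\in\BZ[Q_{j+1}]$. By induction, there is a representation $\theta'$ of $Q$ that makes the last nonzero $f_l$ invertible. Then
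$$\det\Big(\sum_l\zeta^l\,\theta'(f_ly^l)\Big)$$
is a nonzero Laurent polynomial in $\zeta$. Choose a root of unity $\zeta$, of order $p^c$, at which it does not vanish.

The quotient of $Q/Q_{j+1}$ by the central subgroup $\langle y^{p^c}\rangle$ is a finitely generated nilpotent group with only $p$-torsion. It is therefore residually a finite $p$-group, and has a finite $p$-group quotient in which $y$ has order $p^c$. Let $\theta''$ be the $\zeta$-eigenspace of $y$ in the regular representation of that quotient. Then $Q_{j+1}$ acts trivially in $\theta''$, and $y$ acts as the scalar $\zeta$. So $\theta=\theta'\otimes\theta''$ makes $f$ invertible.
\end{proof}

Recall that $\BZ[Q]$ is a Noetherian domain, so it has a two-sided Ore division ring of fractions. Applying the lemma to a product, we can make any finite set of nonzero elements invertible simultaneously.

\subsection{Proof of Proposition \ref{special}}

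\begin{proof}
Choose $c\ge0$ such that $\deg M_i^l\le c$ for all $i$ and all $0\le l\leq d$. Fix an integer $j>\max(c,d)$. Choose a torsion free nilpotent quotient $Q$ of $G$ through which $\xi$ factors, and into which the supports of the entries of all the $M_i^j$ inject. From now on we work over $\BZ[Q]$. The degrees of the $M_i^j$ are unchanged, the other degrees have not increased, and $\deg(ff')=\deg f+\deg f'$.

Fix $M=M_i$, and let $s=s(M_i)$ be the number computed over $G$. Some standard basis row vector $v$ satisfies $\deg(vM^j)\geq js$. Let $e\le d$ be least such that $v,vM,\dots,vM^e$ are left linearly dependent over the division ring. Clearing denominators gives
\begin{equation}\label{relation}
\sum_{l=0}^ef_l\,vM^l=0,\qquad f_l\in\BZ[Q],\quad f_e\neq0.
\end{equation}
Since $M$ is invertible, some $f_l$ with $l<e$ is nonzero. Put
$$\mu=\max_{l<e}\frac{\deg f_l-\deg f_e}{e-l},\qquad \delta_h=\deg(vM^h)-h\mu.$$
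Multiplying \eqref{relation} on the right by $M^h$ gives $\delta_{h+e}\leq\max_{l<e}\delta_{h+l}$. Hence $\delta_j\le\max_{l<e}\delta_l$, and so
$$js\leq\deg(vM^j)\le c+\max_{l<e}\,(j-l)\mu.$$
As $js>c$, we have $\mu>0$. It follows that $\mu\geq s-c/j>s-1$.

Let $V$ be the $e\times d$ matrix with rows $v,\dots,vM^{e-1}$. It has a right inverse over the division ring. So $VU=fI$ for some matrix $U$ over $\BZ[Q]$ and some nonzero $f\in\BZ[Q]$.

The \emph{top part} of a nonzero element is the sum of its terms of maximal degree. By Lemma \ref{invert}, choose $\theta$ so that the top parts of $f$ and of all the nonzero $f_l$ become invertible. We do this for all the $M_i$ at once. Each of these elements $x$ then satisfies
\begin{equation}\label{top}
\theta_z(x)=z^{\deg x}\big(\text{an invertible constant matrix}+O(z^{-1})\big).
\end{equation}
In particular, the $eD$ rows of $\theta_z(V)$ are independent. By \eqref{relation}, their span is invariant under right multiplication by $\theta_z(M)$, which acts on it by a block companion matrix. Up to a nonzero factor, the characteristic polynomial of that matrix is
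$$P(t)=\det\Big(\sum_{l=0}^e\theta_z(f_l)\,t^l\Big).$$

Let $N(\nu)=\max_l(\deg f_l+l\nu)$. Suppose $t\in k$ and the maximum defining $N(\log|t|)$ is attained by only one $l$. Then \eqref{top} gives $\log|P(t)|=D\cdot N(\log|t|)$. So the Newton polygon of $P$ is that of $N$, scaled by $D$. The slope of $N$ increases by at least $1$ at $\nu=\mu$. Hence $P$ has at least $D$ roots with $\log|t|=\mu$.
\end{proof}

\section{Eigenvalues of random words in virtually solvable groups}\label{diff}

Give $k^N$ the maximum norm. Let $w_m\in\Phi$ be a product of $m$ independent, uniformly chosen letters. The following bound does not involve the index of a solvable subgroup.

\begin{prop}\label{diffusive}
Suppose $\Phi$ acts linearly on $k^N$ with virtually solvable image, and that each letter has operator norm at most $e^L$. Let $\lambda_1(w),\dots,\lambda_N(w)$ be the eigenvalues of $w$. Then
$$\BE\sum_{i=1}^N\big(\log|\lambda_i(w_m)|\big)^2\leq NL^2m.$$
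\end{prop}

\begin{proof}
By the Lie--Kolchin theorem, some full flag has a finite $\Phi$-orbit. Let $\Omega$ be the finite set of pairs $\omega=(V_\bullet,i)$, with $V_\bullet$ in this orbit and $1\le i\le N$. Give $\Omega$ the uniform probability measure. Attach to $\omega$ the one dimensional space $V_i/V_{i-1}$, with the quotient norm.

An element $w$ maps the space attached to $\omega$ to the space attached to $w\omega$, multiplying norms by some number $e^{c(w,\omega)}$. We have
$$c(vw,\omega)=c(v,w\omega)+c(w,\omega),\qquad |c(s,\omega)|\leq L\ \text{ for each letter }s.$$
Let $\bar c(w,\omega)$ be the average of $c(w,\cdot)$ over the $\langle w\rangle$-orbit of $\omega$. Some power of $w$ fixes every flag in the orbit. Looking at that power, we see that for each flag the $N$ numbers $\bar c(w,(V_\bullet,i))$ are the numbers $\log|\lambda_i(w)|$, in some order. Thus
\begin{equation}\label{mean}
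\frac1N\sum_i\big(\log|\lambda_i(w)|\big)^2=\BE_\omega\,\bar c(w,\omega)^2.
\end{equation}

Adding a coboundary $h(w\omega)-h(\omega)$ to $c$ does not change $\bar c$. Regard cocycles as functions on $\{\text{letters}\}\times\Omega$, and replace $c$ by its projection orthogonal to the coboundaries. Its mean square on this set is still at most $L^2$. Since $c(s^{-1},s\omega)=-c(s,\omega)$, orthogonality means that $\sum_sc(s,\omega)=0$ for every $\omega$.

Build $w_m$ by multiplying by letters on the left, and choose $\omega$ uniformly. Then $c(w_m,\omega)$ is a martingale in $m$. Each $w_m\omega$ is uniformly distributed, so the increments have mean square at most $L^2$. Hence $\BE\,c(w_m,\omega)^2\le L^2m$. Averaging over $\langle w\rangle$-orbits does not increase the mean square, so \eqref{mean} gives the result.
\end{proof}

\section{Proof of Theorem \ref{main}}

We use two facts about subgroups of $\GL_N$ over a field of characteristic zero. Such a group is virtually solvable if and only if it has no nonabelian free subgroup \cite{Ti}. The virtually solvable ones have solvable normal subgroups of index and derived length bounded in terms of $N$ \cite[Chapters 3 and 10]{We}, so they all satisfy a common nontrivial law in two variables.

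\subsection{The implication (1)$\Rightarrow$(2)}
Rationally, $\rho_{K_r}$ is a quotient of $\rho_{K_{r+1}}$. So suppose, for a contradiction, that $\Gamma$ is not essentially polynomial and that every $\rho_{K_r}(\Gamma)$ is virtually solvable.

Take a ping-pong system in $\Gamma$, by Proposition \ref{exists}. Let $K$ be the last term of the mod $p$ tower that contains $u$. Then $u$ is nonzero in $H_1(K,\BZ)$. The $F$-conjugates of $u$ represent finitely many classes in $H_1(K,\BZ)$, all nonzero. Choose $\xi:K\to\BZ$ with
$$\xi(huh^{-1})\neq0\qquad\text{for all }h\in F.$$

The image of $\Phi$ under $\rho_K$ is virtually solvable, so the kernel is nontrivial. By Lemma \ref{normal}, we may assume that $\Phi$ acts trivially on $H_1(K,\BZ)$. This does not change $u$, $K$ or $\xi$. The group $G=K\rtimes\Phi$ is now residually torsion free nilpotent, by the theorem of Falk and Randell \cite{FR}. The homomorphism $\xi$ extends to $G$ with $\xi(\Phi)=0$.

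Let $y_1,\dots,y_d$ be a basis of $K$, and let $I$ be the augmentation ideal of $\BZ[K]$. The left $\BZ[G]$-module $\BZ[G]\otimes_KI$ is free on the elements $1\otimes(y_i-1)$. The group $\Phi$ acts on it by the module automorphisms
$$w\cdot(g\otimes x)=gw^{-1}\otimes w(x).$$
On row vectors, $w$ acts by the \emph{Magnus matrix}
$$M(w)=\Big(w^{-1}\,\frac{\partial\, w(y_i)}{\partial y_j}\Big)_{i,j}\in\GL_d(\BZ[G]),$$
where the derivatives are Fox derivatives. Note that $M(vw)=M(w)M(v)$.

Write $\deg^\pm(w)$ and $s^\pm(w)$ for the numbers $\deg M(w)$ and $s(M(w))$ computed with $\pm\xi$. Let $|w|_a$ be the number of occurrences of the letter $a$ in the cyclic reduction of $w$.

\begin{lemma}\label{ballistic}
For every $w\in\Phi$ we have $s^+(w)+s^-(w)\geq|w|_a$.
\end{lemma}

\begin{proof}
Choose coset representatives for $K$ in $F$. Define a height function on the vertices of $T$ by $\eta(\kappa x)=\xi(\kappa)$, where $\kappa\in K$ and $x$ is a representative. Then $\eta(\kappa h)=\xi(\kappa)+\eta(h)$ for all $h\in F$.

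For each letter $s$, choose $\gamma_s\in[K,K]$ whose axis $\ell_s$ contains $\tau_s$. This is possible because the endpoint pairs of the axes of a nontrivial normal subgroup are dense in $\partial F\times\partial F$. Below, $C$ denotes a constant independent of $w$.

\emph{Upper bound for heights.} No cancellation occurs in the Fox derivatives of a reduced word. So every prefix of the reduced word $w(y_i)$ in the $y_j^{\pm1}$ is within one letter of the support of one of these derivatives. Hence $\xi$ of that prefix lies in the interval
$$J=[-\deg^-(w)-C,\ \deg^+(w)+C].$$
Write $\gamma_s$ as a fixed word in the $y_i$, and substitute $w(y_i)$ for $y_i$. As $w$ preserves $\xi$, the values of $\xi$ on the prefixes of the resulting word lie in $J$, after enlarging $C$.

The geodesics joining consecutive prefixes cover $[1,w(\gamma_s)]\subset T$. Enlarging $C$ again, all heights on $[1,w(\gamma_s)]$ lie in $J$. The axis $w(\ell_s)$ is covered by the translates of this geodesic under powers of $w(\gamma_s)$, and $\xi(w(\gamma_s))=0$. So all heights on $w(\ell_s)$ lie in $J$.

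\emph{Lower bound for heights.} Let $w=t_q\cdots t_1$ be reduced, and choose $s\ne t_1^{-1}$. We claim that $t_i\cdots t_1(\ell_s)$ contains segments $h\tau_{t_i}$ and $\kappa h\tau_{t_i}$, where $\kappa\in K$ and $\xi(\kappa)$ is at least the number of $a$'s among $t_1,\dots,t_i$. For $i=0$ this holds with $t_0=s$ and $h=\kappa=1$.

Apply the next letter $t$. The image contains $h'\tau_t$ and $t(\kappa)h'\tau_t$, where $h'=t(h)g$ and $g$ comes from the ping-pong system. Since $\xi(t(\kappa))=\xi(\kappa)$, this proves the inductive step when $t\ne a$.

When $t=a$, the image also contains $\kappa'h'\tau_a$ and $t(\kappa)\kappa'h'\tau_a$, where $\kappa'=h'uh'^{-1}$. We have $\xi(\kappa')\neq0$. If $\xi(\kappa')>0$, keep the translates by $h'$ and $t(\kappa)\kappa'h'$. If $\xi(\kappa')<0$, keep the translates by $\kappa'h'$ and $t(\kappa)h'$. In both cases the difference of heights increases by at least $1$. This proves the claim.

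Together, the two bounds show that $\deg^+(w)+\deg^-(w)+2C$ is at least the number of $a$'s in the reduced word $w$. Apply this to the powers of a cyclically reduced word, and use the conjugation invariance of $s^\pm$.
\end{proof}

\begin{lemma}\label{generic}
Let $\theta:G\to\GL_D(\BC)$ have image a finite $p$-group. Then the matrices $\theta_z(M(w))$, $w\in\Phi$, form a virtually solvable group. This holds for $-\xi$ as well as for $\xi$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a root of unity of $p$-power order, and put $z=\zeta$. The representation $\theta_\zeta$ has image a finite $p$-group, so its kernel contains some $K_r\le K$. Let $E$ be the right $G$-module $\BC^D$ given by $\theta_\zeta$. The matrices $\theta_\zeta(M(w))$ describe the action of $\Phi$ on the middle term of the exact sequence
$$0\to H_1(K,E)\to E\otimes_KI\to E.$$

The finite index subgroup $\Phi'=\Phi\cap\ker\theta_\zeta$ preserves this sequence and acts trivially on $E$. As a $\Phi'$-module, $H_1(K,E)$ is a quotient of $H_1(K_r,E)=H_1(K_r,\BC)^D$. So $\Phi'$ acts on $H_1(K,E)$ through a virtually solvable group. Its action on $E\otimes_KI$ is an extension of that group by an abelian group. Hence the matrices $\theta_\zeta(M(w))$ form a virtually solvable group.

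For infinitely many $\zeta$, these groups therefore satisfy the common law of the virtually solvable subgroups of $\GL_{dD}(\BC)$. Matrix entries are Laurent polynomials in $z$, so the law also holds when $z$ is a variable. The group then has no nonabelian free subgroup.
\end{proof}

We can now finish the argument. Let $L\geq0$ bound $\deg^\pm$ on the four letters. The random walk on $\Phi$ has speed $1/2$, each letter has asymptotic frequency $1/4$ in the reduced word, and cyclic reduction removes $o(m)$ letters. So $|w_m|_a/m\to1/8$ in probability.

Fix a large $m$. Then $|w_m|_a\geq m/10$ with probability at least $1/2$. By Lemma \ref{ballistic}, after replacing $\xi$ by $-\xi$ if necessary,
$$\mathrm{Prob}\big(s^+(w_m)\geq m/20\big)\geq 1/4.$$
Apply Proposition \ref{special} to the finitely many matrices $M(w)$ for which $w$ has length at most $m$ and $s^+(w)\geq m/20$. This gives a representation $\theta$, of some dimension $D$.

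Each letter acts on $k^{dD}$ with norm at most $e^L$. By Lemma \ref{generic} and Proposition \ref{diffusive},
$$\frac14\,D\Big(\frac m{20}-1\Big)^2\ \le\ \BE\sum_{i=1}^{dD}\big(\log|\lambda_i(w_m)|\big)^2\ \le\ dD\,L^2m.$$
The factor $D$ cancels, and $d$ and $L$ do not depend on $m$. This is a contradiction for large $m$. \qed

\subsection{The implications (2)$\Rightarrow$(3)$\Rightarrow$(4)}
The first is trivial. For the second, suppose $\rho_K(\Gamma)$ is not virtually solvable. The retraction $F_m\to F_n$ that kills the additional generators is $\Gamma$-equivariant. Choose a characteristic finite index subgroup $K'<F_m$ inside the preimage of $K$. Then $H_1(K',\BC)\to H_1(K,\BC)$ is surjective and $\Gamma$-equivariant. So $\rho_{K'}(\Gamma)$ is not virtually solvable. \qed

\subsection{The implication (4)$\Rightarrow$(1)}
Fix a finite dimensional complex representation of $\Aut(F_m)$. Call a subgroup \emph{small} if its image has no nonabelian free subgroup. If a small subgroup is normalized by another, their product is small. It suffices to prove that essentially polynomial subgroups of $\Aut(F_n)$ are small.

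We use the theorem of Formanek and Procesi \cite{FP}: for any group $A$ and any finite dimensional representation of
$$\big\langle A\times A,\ t\ \big|\ t(g,g)t^{-1}=(1,g)\text{ for all }g\in A\big\rangle,$$
the image of $A\times1$ is virtually solvable.

Write $F_m=A*C$, where $C$ has a basis $y,y',\dots$ with at least two elements. For $g\in A$, let $\beta_g$ send $y\mapsto yg$ and let $\beta'_g$ send $y'\mapsto y'g$, each fixing $A$ and the other basis elements. Let $t$ send $y'\mapsto y'y$ and fix the rest. Write $\iota_x$ for conjugation by $x$ on $F_m$. Then
$$t^{-1}\beta_gt=\beta'_g\beta_g,\qquad \iota_y^{-1}\beta_g\iota_y=\iota_g\beta_g.$$
The groups $\beta'_A$ and $\iota_A$ both commute with $\beta_A$, so both are small. By symmetry, the group that multiplies any one basis element of $C$ by elements of $A$, on the left or on the right, is small.

These groups commute with each other and with $\iota_A$. Their product with $\iota_A$ contains $\Inn(A)$, extended by the identity on $C$. So this copy of $\Inn(A)$ is small.

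\emph{Claim.} Let $F_m=B*C$ with $C$ of rank at least two. Suppose $P\le\Aut(B)$ acts trivially on $H_1(B,\BZ/3)$ and preserves a filtration of $B$ with only one-edge steps. Then $P$, extended by the identity on $C$, is small.

We induct on the rank of $B$, the case of rank one being clear. The last step of the filtration is $B=A*A'$ or $B=A*\langle x\rangle$. Let $P_A\le\Aut(A)$ be the full preimage of the restriction of $P$ to $\Out(A)$, and define $P_{A'}$ likewise. These groups are small by induction. The usual description of the stabilizer of a one-edge free splitting \cite{Le} gives, in the two cases,
$$P\le\Inn(B)\cdot(P_A\times P_{A'}),\qquad P\leq\Inn(B)\cdot\big((A\times A)\rtimes P_A\big).$$
Here $A\times A$ acts by multiplying $x$ on the left and on the right. All the factors are small, which proves the claim.

Now let $\Gamma\le\Aut(F_n)$ be essentially polynomial. It has a finite index subgroup $\Gamma_0$, acting trivially on $H_1(F_n,\BZ/3)$, such that some $\Gamma_0^{(j)}$ has only polynomially growing elements. By (A) and the claim, every finitely generated subgroup of $\Gamma_0^{(j)}$ is small. So $\Gamma_0^{(j)}$ is small, and hence so is $\Gamma$. \qed

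\subsection{Proof of Corollary \ref{out}}
Let $\widehat\Gamma\le\Aut(F)$ be the preimage of $\Gamma$, and choose $K$ so that $\rho_K(\widehat\Gamma)$ is not virtually solvable. Let $R$ be the ring of endomorphisms of $H_1(K,\BZ)$ that commute with the deck group $F/K$. Additively, $R\cong\BZ^N$ for some $N$. The group $\Aut(F)$ acts on $R$ by conjugation, and $\Inn(F)$ acts trivially. This gives a representation $\Out(F)\to\GL_N(\BZ)$.

The finite index subgroup of $\widehat\Gamma$ that acts trivially on $F/K$ is mapped by $\rho_K$ into $R^\times$. The kernel of the conjugation action of $R^\times$ on $R$ is abelian. So the image of $\Gamma$ in $\GL_N(\BZ)$ is not virtually solvable. \qed

\section{Proof of Theorem \ref{finite}}

We first treat subgroups that are not virtually abelian.

\begin{prop}\label{nonsolv}
If $\Gamma\le\Out(F)$ is not virtually abelian, then its image in some finite quotient of $\Out(F)$ is not solvable.
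\end{prop}

\begin{proof}
Suppose first that $\Gamma$ is not essentially polynomial, and take the representation from Corollary \ref{out}. By Zassenhaus's theorem \cite[Chapter 3]{We}, solvable subgroups of $\GL_N$ over any field have derived length bounded in terms of $N$. If the image of $\Gamma$ were solvable modulo every prime, it would therefore be solvable. So reduction modulo some prime gives the required quotient.

Now suppose that $\Gamma$ is essentially polynomial. By the Tits alternative \cite{BFH1,BFH2,BFH3}, it contains a nonabelian free group. Passing to a subgroup, we find a free group $P\le\Gamma\cap\IA_n(3)$ of rank two with polynomially growing elements. By (A), it preserves a filtration with only one-edge steps.

Among the components of the terms of this filtration, choose $[B]$ of least rank such that the restriction of $P$ to $\Out(B)$ is not solvable. This component is created by a step $B=A*A'$ or $B=A*\langle x\rangle$. Some term $P'$ of the derived series of $P$ restricts trivially to $\Out(A)$, and to $\Out(A')$ in the first case.

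The restriction of $P'$ to $\Out(B)$ is not solvable, and it lies in the group of twists \cite{Le}. In the first case this group is $\Inn(A)\times\Inn(A')$. In the second it consists of the maps that fix $A$ and send $x\mapsto gxg'$ with $g,g'\in A$. There $A$ must be nonabelian, and the group is $A\times A$. Exchanging $A$ and $A'$ if necessary, one of the two coordinate projections of $P'$ is a nonabelian subgroup $H\le A$.

Embed $A$ in $\mathrm{SL}_2(\BZ)$. For a large prime $q$, the reduction $f:A\to Q=\mathrm{PSL}_2(\mathbb F_q)$ maps $H$ onto $Q$, by strong approximation \cite{MVW}. Consider the homomorphisms $B\to Q$ that extend $f$. In the first case, require also that the restriction to $A'$ be conjugate to a fixed homomorphism $f'$ with nontrivial cyclic image.

Since $f$ is onto and $Q$ has trivial center, these homomorphisms are pairwise nonconjugate. Their conjugacy classes form a $P'$-invariant set. In the first case this set is the $Q$-conjugacy class of $f'$, and $P'$ acts on it by conjugation through $f(H)=Q$. In the second case the set is $Q$, and $P'$ acts by left and right multiplication through a subgroup of $Q\times Q$ that projects onto one factor. In both cases the induced permutation group is not solvable.

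Since $B$ is a free factor, restriction from $\Hom(F,Q)/Q$ to $\Hom(B,Q)/Q$ is surjective. It is also $P$-equivariant. So the action of $\Out(F)$ on the finite set $\Hom(F,Q)/Q$ gives the required quotient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Only the ``if'' directions need proof. We use the fact that, for each prime $q$, the kernel of the action of $\Out(F)$ on $H_1(F,\BZ/q)$ is residually a finite $q$-group \cite{Pa}. In particular, $\Out(F)$ is residually finite. Also, an element of infinite order has order divisible by $q$ in some finite quotient of $\Out(F)$.

Suppose that all the finite images of $\Gamma$ are solvable. By Proposition \ref{nonsolv}, $\Gamma$ has a normal abelian subgroup $A$ of finite index. We may take $A$ to be torsion free, since $\Out(F)$ is virtually torsion free.

Let $N$ be a term of the derived series of $\Gamma$ whose image in $\Gamma/A$ is perfect. Let $U$ be the kernel of the map from $\Gamma$ to a finite quotient of $\Out(F)$. Since $\Gamma/U$ is solvable, we have $N\le UA$, and so $[N,A]\le U$. By residual finiteness, $[N,A]=1$. The center of $N$ thus has finite index, and $[N,N]$ is finite by Schur's theorem. It injects into a finite image of $\Gamma$, so it is solvable. Hence $\Gamma$ is solvable.

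Suppose now that all the finite images are nilpotent. Choose a prime $q$ that does not divide $[\Gamma:A]$. In each finite image, the Sylow $q$-subgroup is a direct factor contained in the image of $A$, so it is abelian. Every commutator therefore has order prime to $q$ in every finite image. It follows that no element $[g,x]$ with $g\in\Gamma$ and $x\in A$ has infinite order. These elements lie in $A$, so they are trivial, and $A$ is central.

By Schur's theorem again, $[\Gamma,\Gamma]$ is finite. So $\Gamma$ embeds in the product of its abelianization with one of its finite nilpotent images, and is nilpotent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{frattini}]
Let $\Gamma\le\Out(F_n)$. In any finite quotient of $\Out(F_n)$, the finite index Frattini subgroup of $\Gamma$ maps into the Frattini subgroup of the image of $\Gamma$. The Frattini subgroup of a finite group is nilpotent, so Theorem \ref{finite} applies. The case of $\Aut(F_n)$ follows from its embedding in $\Out(F_{n+1})$.
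\end{proof}

\end{document}
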